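\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,theorem}
\theoremstyle{change}
{\theorembodyfont{\slshape}
\newtheorem{thm}{Theorem.}[section]
\newtheorem{lemma}[thm]{Lemma.}
\newtheorem{prop}[thm]{Proposition.}
\newtheorem{cor}[thm]{Corollary.}}
{\theorembodyfont{\rmfamily}\newtheorem{rem}[thm]{Remark.}}
\numberwithin{equation}{section}
\newcommand{\pf}[1][Proof.]{\medskip\noindent{\it #1} }
\newcommand{\qed}{\nobreak\quad$\scriptstyle\blacksquare$\medskip}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\D{{\mathcal D}}
\def\F{{\mathcal F}}
\def\CH{{\mathcal H}}
\def\CM{{\mathcal M}}
\def\CN{{\mathcal N}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\He}{He}

\begin{document}
\title{\bf Entropy Increments and the Distance to\\ Gaussian and Semicircular Laws}
\author{Claude}
\date{Autonomous unpublished manuscript}
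\maketitle

\begin{abstract}
\noindent H.~Schultz has shown that the entropy of the normalized sums $S_n$ of i.i.d.\ random variables increases strictly unless the summands are Gaussian, and that semicircular elements play the same role for free entropy. We make both statements quantitative. In the classical case, $H(S_{n+1})-H(S_n)$ is at least $c/n$ times the squared Hellinger distance from $S_n$ to the Gaussian laws. This holds in every dimension, with a universal constant $c>0$, as soon as $H(S_n)$ is finite. The order in $n$ and the power of the distance are optimal. We obtain the corresponding dimension-free stability theorem for the Shannon--Stam inequality as well. In the free case we bound the increment from below by a multiple of the free entropy gap, for any number of variables and for fractional convolution powers. This settles an equality problem of D.~Shlyakhtenko and T.~Tao.
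\end{abstract}

\section{Introduction.}

A random vector $X$ in $\R^d$ has finite entropy if it has a density $f$ for which $f\log f$ is integrable. Its entropy is then $H(X)=-\int f\log f$, and $H(X+Y)$ is well defined in $[H(X),\infty]$ for every $Y$ independent of $X$. Let $G$ be a standard Gaussian vector independent of $X$, let $f_t$ be the density of $X^{(t)}=X+\sqrt t\,G$, and denote the score and the Fisher information of $X^{(t)}$ by
\[
j_t(X)=-\nabla\log f_t(X^{(t)})=t^{-1/2}\,\E[G\,|\,X^{(t)}],\qquad F(X^{(t)})=\E|j_t(X)|^2 .
\]
When $X$ has finite entropy and finite variance, de Bruijn's identity gives (cf.\ \cite{B,CS})
\begin{equation}\label{bruijn}
H(X)=\frac12\int_0^\infty\Big[\frac d{1+t}-F(X^{(t)})\Big]dt+\frac d2\log(2\pi e).
\end{equation}

Let $X_1,X_2,\ldots$ be i.i.d., and put $S_n=(X_1+\cdots+X_n)/\sqrt n$. The Shannon--Stam inequality \cite{St} implies that $H(S_2)\ge H(S_1)$, and S.~Artstein, K.~Ball, F.~Barthe and A.~Naor \cite{ABBN} proved that $H(S_{n+1})\ge H(S_n)$ for all $n$. Working on the real line with finite variance, H.~Schultz \cite{Sc} showed that equality forces $X_1$ to be Gaussian. One would like to know what a {\it small} increment forces.

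This question has mostly been studied for two summands. Lower bounds in terms of relative entropy are known under a Poincar\'e inequality \cite{BBN,JB} and under log-concavity \cite{BN,EM}. Without such hypotheses, T.~Courtade, M.~Fathi and A.~Pananjady \cite{CFP} showed that stability fails both in relative entropy and in quadratic Wasserstein distance. Qualitative results were obtained in \cite{CS,GK}. The closest result that we know of is due to N.~El~Fartass, L.~Gavalakis and I.~Kontoyiannis \cite{EGK}: in a fixed dimension, for two summands with equal weights and with no moment assumption, the $L^1$ distance to the Gaussians tends to zero with the deficit. Their theorem provides no rate.

For probability measures, or random vectors with these laws, write
\[
\D(\mu,\nu)=\int\big(\sqrt{d\mu}-\sqrt{d\nu}\big)^2\in[0,2],\qquad \D(X)=\inf_{b\in\R^d,\ \Sigma>0}\D\big(X,\CN(b,\Sigma)\big).
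\]
This is the squared Hellinger distance, and $\|\mu-\nu\|_1^2\le4\D(\mu,\nu)$. Our main result (Theorem~\ref{classical}) is that
\[
H(S_{n+1})-H(S_n)\ \ge\ \frac cn\,\D(S_n)
\]
whenever $H(S_n)$ is finite, with $c>0$ independent of $n$, of $d$ and of the law of $X_1$. The two sides have the same order for gamma distributions. Theorem~\ref{stam} is the analogous estimate for two summands with different laws and arbitrary weights. We make no attempt to find a good numerical value of $c$.

As in \cite{Sc}, we start from the projection argument behind monotonicity and use Hermite polynomials. We expand in the added noise only, and find that a small increment makes the F\"ollmer drift of $S_n$, up to a linear term, nearly a function of the endpoint of the path. Most of the work consists in showing that this forces $S_n$ to be nearly Gaussian. The F\"ollmer drift was applied to entropy inequalities by J.~Lehec \cite{L}, and to their stability in \cite{EM,ELS}. We pass from local to global estimates by continuity along a flow. This idea was used by M.~Christ \cite{Ch}, and in \cite{DEFFL}, where dimension-free stability of the Gaussian logarithmic Sobolev inequality is proved.

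\medskip
\noindent For the free case, let $x=(x_1,\ldots,x_m)$ be self-adjoint elements of a von Neumann algebra $\CM$ with a faithful normal tracial state $\tau$. Following D.~Voiculescu \cite{V2}, vectors $\xi_1,\ldots,\xi_m\in L^2(W^*(x))$ are called the conjugate variables of $x$ if
\begin{equation}\label{conj}
\tau(\xi_iP(x))=(\tau\otimes\tau)(\partial_iP(x))
\end{equation}
for all $i$ and all noncommutative polynomials $P$, where $\partial_i$ is the $i$th free difference quotient. Put $\Phi^*(x)=\sum_i\|\xi_i\|_2^2$ if they exist, and $\Phi^*(x)=\infty$ otherwise. With $s$ a standard semicircular family free from $x$ and $x^{(t)}=x+\sqrt t\,s$, the non-microstates free entropy is
\begin{equation}\label{chi}
\chi^*(x)=\frac12\int_0^\infty\Big[\frac m{1+t}-\Phi^*(x^{(t)})\Big]dt+\frac m2\log(2\pi e).
\end{equation}
For $m=1$ it is the usual free entropy $\chi$.

D.~Shlyakhtenko \cite{Sh} proved monotonicity along normalized free sums, and Schultz \cite{Sc} determined the equality case for $m=1$. Shlyakhtenko and T.~Tao \cite{ST} extended monotonicity to fractional convolution powers of $m$-tuples. They characterized equality for $m=1$ and posed the case of several variables as an open problem (after \cite[Proposition~2.6]{ST}). Theorem~\ref{free} gives a quantitative solution. In contrast with the classical theorem, it controls the whole entropy gap, and its constant depends on an operator norm.

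\section{The Free Case.}

Translating the $x_i$ by scalars changes neither $\Phi^*$ nor $\chi^*$, so we assume that $\tau(x_i)=0$. Let $p\in\CM$ be a projection of trace $\alpha\in(0,1)$ which is free from $x$. For $y\in L^2(\CM)$ put $\hat y=\alpha^{-1/2}pyp$, regarded in $L^2(p\CM p,\alpha^{-1}\tau)$. We use two known facts.
\begin{enumerate}
\item[(a)] The free cumulants of order $r$ of $\hat x$ are $\alpha^{r/2-1}$ times those of $x$ \cite[Lecture~14]{NS}. Thus $\hat x$ realizes the normalized free convolution power of order $1/\alpha$.
\item[(b)] If $x$ has conjugate variables $\xi_i$, then the orthogonal projections of the $\hat\xi_i$ onto $L^2(W^*(\hat x))$ are the conjugate variables of $\hat x$ \cite[Proposition~2.3 and proof of Theorem~2.4]{ST}.
\end{enumerate}
Let $\Sigma=(\tau(x_ix_j))_{i,j}$ be the common covariance matrix of $x$ and $\hat x$, let $\gamma$ be its least eigenvalue, and put $\rho=\|\sum_i\hat x_i^2\|^{1/2}$. The aim of this section is the following estimate.

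\begin{thm}\label{free}
If $\chi^*(x)>-\infty$, then $\gamma>0$ and
\begin{equation}\label{freeineq}
\chi^*(\hat x)-\chi^*(x)\ \ge\ \frac{(1-\alpha)\gamma}{10\rho^2}\Big(\frac12\log\det(2\pi e\Sigma)-\chi^*(x)\Big).
\end{equation}
In particular, $\chi^*(\hat x)=\chi^*(x)$ if and only if $x$ is a semicircular family with covariance $\Sigma$.
\end{thm}

\begin{prop}\label{freefisher}
If $\Phi^*(x)<\infty$, then $\gamma>0$ and
\begin{equation}\label{ff}
\Phi^*(x)-\Phi^*(\hat x)\ \ge\ \frac{(1-\alpha)\gamma}{2\rho^2}\big(\Phi^*(x)-\Tr\Sigma^{-1}\big).
\end{equation}
The last factor is nonnegative, and it vanishes exactly when $x$ is a semicircular family.
\end{prop}

The equality arguments in \cite{Sc,ST} rest on the fact that a single variable commutes with its conjugate variable. We replace this by an identity of Voiculescu \cite{V3}, whose proof we recall.

\begin{lemma}\label{comm}
If $x$ has conjugate variables $\xi_i$, then $\sum_i[\xi_i,x_i]=0$.
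\end{lemma}

\pf Let $P=x_{i_1}\cdots x_{i_r}$, and put $t_l=\tau(x_{i_1}\cdots x_{i_l})\tau(x_{i_{l+1}}\cdots x_{i_r})$ for $0\le l\le r$. By \eqref{conj} and traciality,
\[
\sum_i\tau([\xi_i,x_i]P)=\sum_i\tau\big(\xi_i(x_iP-Px_i)\big)=\sum_{l=1}^r(t_l-t_{l-1})=0 .
\]
The monomials span a dense subspace of $L^2(W^*(x))$. \qed

\pf[Proof of Proposition~\ref{freefisher}.] By \eqref{conj}, $\tau(\xi_i)=0$ and $\tau(\xi_ix_j)=\delta_{ij}$. Hence $\Sigma$ is invertible, the vectors $\xi_i'=\xi_i-(\Sigma^{-1}x)_i$ are orthogonal to all the $x_j$, and
\[
\sum_i\|\xi_i'\|_2^2=\Phi^*(x)-\Tr\Sigma^{-1}.
\]
This vanishes exactly when $\xi=\Sigma^{-1}x$, that is, when \eqref{conj} is the recursion which determines the moments of a semicircular family with covariance $\Sigma$.

Let $\eta_i$ be the conjugate variables of $\hat x$, and put $e_i=\hat\xi_i-\eta_i$. Freeness gives $\|\hat\xi_i\|_2=\|\xi_i\|_2$, so by (b), $\sum_i\|e_i\|_2^2=\Phi^*(x)-\Phi^*(\hat x)$. Both the row and the column with entries $\hat x_i$ have norm $\rho$. Lemma~\ref{comm}, applied to $\hat x$, therefore yields
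\begin{equation}\label{upper}
\Big\|\sum_i[\hat\xi_i,\hat x_i]\Big\|_2^2=\Big\|\sum_i[e_i,\hat x_i]\Big\|_2^2\le4\rho^2\big(\Phi^*(x)-\Phi^*(\hat x)\big).
\end{equation}
The left-hand side can be computed. Put $q=p-\alpha$. By Lemma~\ref{comm}, applied to $x$,
\[
\sum_i[\hat\xi_i,\hat x_i]=\alpha^{-1}pwp,\qquad w=\sum_i(\xi_iqx_i-x_iq\xi_i).
\]
Let $\theta=\sum_i(\xi_i\otimes x_i-x_i\otimes\xi_i)$. The vectors $w,qw,wq,qwq$ lie in different summands of the free product of Hilbert spaces, and $\tau(q^2)=\alpha(1-\alpha)$. Thus in $L^2(\CM,\tau)$,
\[
\|pwp\|_2^2=\big(\alpha^2+\alpha(1-\alpha)\big)^2\|w\|_2^2=\alpha^3(1-\alpha)\|\theta\|^2 .
\]
With the trace $\alpha^{-1}\tau$, the left-hand side of \eqref{upper} is therefore $(1-\alpha)\|\theta\|^2$. Since $\Sigma^{-1}$ is symmetric, $\theta=\sum_i\xi_i'\otimes x_i-\sum_ix_i\otimes\xi_i'$, and these two sums are orthogonal. So
\[
\|\theta\|^2=2\sum_{i,j}\Sigma_{ij}\langle\xi_i',\xi_j'\rangle\ge2\gamma\sum_i\|\xi_i'\|_2^2,
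\]
and \eqref{ff} follows. \qed

\pf[Proof of Theorem~\ref{free}.] Choose $s$ free from $\{x,p\}$. By (a), $\hat s$ is a standard semicircular family free from $\hat x$. We have $\Phi^*(x^{(t)})\ge\Tr(\Sigma+t)^{-1}$, so \eqref{chi} shows that $\gamma>0$ and that
\begin{equation}\label{gap}
\frac12\log\det(2\pi e\Sigma)-\chi^*(x)=\frac12\int_0^\infty\big[\Phi^*(x^{(t)})-\Tr(\Sigma+t)^{-1}\big]dt .
\end{equation}
Since $\Phi^*(x^{(t)})\le m/t$ \cite{V2}, Proposition~\ref{freefisher} applies to $x^{(t)}$. Here $\gamma$ becomes $\gamma+t$, and $\rho$ becomes a number $\rho_t\le\rho+2\sqrt{mt}$. As $\rho^2\ge\Tr\Sigma\ge m\gamma$,
\[
\rho_t^2\le\rho^2\big(1+2\sqrt{t/\gamma}\big)^2\le5\rho^2(\gamma+t)/\gamma .
\]
Integration of \eqref{ff} over $t$ now gives \eqref{freeineq}. If $\chi^*(\hat x)=\chi^*(x)$, then \eqref{gap} vanishes. So $x^{(t)}$ is a semicircular family for almost every $t$, and letting $t\to0$ shows that $x$ is one too. The converse follows from (a). \qed

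For ordinary sums of one variable, this sharpens \cite[Theorem~2.1]{Sc} as follows.

\begin{cor}
Let $y_1,y_2,\ldots$ be free, identically distributed self-adjoint elements of mean $0$ and variance $1$, and let $u_n=(y_1+\cdots+y_n)/\sqrt n$. If $\chi(u_n)>-\infty$, then
\[
\chi(u_{n+1})-\chi(u_n)\ \ge\ \frac{\frac12\log(2\pi e)-\chi(u_n)}{10\,\big(2\sqrt{n+1}+\|y_1\|\big)^2}.
\]
\end{cor}

\pf Take $x=u_n$ and $\alpha=n/(n+1)$. By (a), $\hat x$ has the law of $u_{n+1}$. Finally, $\|y_1+\cdots+y_{n+1}\|\le2\sqrt{n+1}+\|y_1\|$ by \cite{V1}. \qed

\section{The Classical Case.}

In this section $c$ and $C$, with or without indices, denote positive universal constants. In particular they do not depend on $d$. We shall prove two theorems.

\begin{thm}\label{classical}
Let $n\ge1$, and let $X_1,\ldots,X_{n+1}$ be i.i.d.\ random vectors in $\R^d$ such that $S_n$ has finite entropy. Then
\begin{equation}\label{main}
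H(S_{n+1})-H(S_n)\ \ge\ \frac cn\,\D(S_n).
\end{equation}
In particular, if the left-hand side is zero, then $X_1$ is Gaussian.
\end{thm}

\begin{thm}\label{stam}
Let $X,Y$ be independent random vectors in $\R^d$ with finite entropy, and let $0<\lambda<1$. Then
\begin{multline*}
H(\sqrt\lambda\,X+\sqrt{1-\lambda}\,Y)-\lambda H(X)-(1-\lambda)H(Y)\\
\ge\ c\,\lambda(1-\lambda)\inf_{b,b'\in\R^d,\ \Sigma>0}\Big[\D\big(X,\CN(b,\Sigma)\big)+\D\big(Y,\CN(b',\Sigma)\big)\Big].
\end{multline*}
\end{thm}

We write $|\cdot|$ for the Euclidean and the Hilbert--Schmidt norm, and $\Var U=\E|U-\E U|^2$. Let $T$ be a random vector with a density. Given $T$, expand its score in the orthonormal Hermite polynomials of the noise:
\[
j_t(T)=\sum_{\nu\in{\mathbb N}_0^d}g_\nu(T)\He_\nu(G).
\]
The coefficients take values in $\R^d$ and depend on $t$. We have $\E g_0=0$, and the vectors $\E g_\nu$ with $|\nu|=1$ are the columns of $\E[j_tG^{\top}]=\sqrt t\,J_t(T)$, where $J_t(T)=\E[j_tj_t^{\top}]\le I/t$. Define
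\begin{gather*}
w_t(T)=\E\big|j_t(T)-g_0(T)-\sqrt t\,J_t(T)G\big|^2=\sum_{|\nu|=1}\Var g_\nu+\sum_{|\nu|\ge2}\E|g_\nu|^2,\\
W(T)=\int_0^\infty w_t(T)\,dt,\qquad K(T)=\int_0^\infty t\,\Big|J_t(T)-\frac I{1+t}\Big|^2dt .
\end{gather*}
These quantities are invariant under translation of $T$. The entropy increment will control $W$, and $K$ will be made small by a linear change of variables. The central estimate is:

\begin{prop}\label{key}
For every random vector $T$ with a density,
\[
\inf_{b\in\R^d}\D\big(T,\CN(b,I)\big)\le C\big(W(T)+K(T)\big).
\]
\end{prop}

We first express the right-hand side on path space. Let $Q$ be Wiener measure on the continuous paths $[0,1]\to\R^d$, with coordinate process $(B_r)$ and filtration $(\F_r)$. Let $\phi$ be the density of $T$ with respect to $\CN(0,I)$, and put $P=\phi(B_1)Q$. Under $P$ we identify $T$ with $B_1$. Under both measures, $\beta_r=B_r-rB_1$ is a Brownian bridge independent of $B_1$.

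The density of $P$ on $\F_r$ is $\phi_r(B_r)$, where $\phi_r(x)=\E\phi(x+\sqrt{1-r}\,G)$ is smooth and positive for $0<r<1$. The F\"ollmer drift is $v_r=\nabla\log\phi_r(B_r)$. Put $e_r=\int_0^r|v_s|^2ds$. Since $\phi_r(B_r)$ is a positive continuous $Q$-martingale on $[0,1)$, we have $e_r<\infty$ a.s.\ for $r<1$, and
\begin{equation}\label{ell}
\ell_r:=\log\phi_r(B_r)=\int_0^rv\cdot dB-\tfrac12e_r=\int_0^rv\cdot d\tilde B+\tfrac12e_r .
\end{equation}
By Girsanov's theorem, $\tilde B_r=B_r-\int_0^rv_s\,ds$ is a Brownian motion under $P$.

With $r=1/(1+t)$ and $\sqrt t\,G=\beta_r/r$, we have $B_r/r=T^{(t)}$ and $v_r=(B_r-j_t(T))/r$. Consequently, $P$-a.s.,
\begin{equation}\label{decomp}
v_r=m_r+M_r\beta_r+z_r,
\end{equation}
where
\[
m_r=T-g_0(T)/r,\qquad M_r=(rI-J_t)/r^2,\qquad z_r=-\big(j_t-g_0(T)-\sqrt t\,J_tG\big)/r .
\]
Note that $v_r-B_r/r$ is square integrable. So conditional means and variances of $v_r$, given the position of the path at a later time, make sense even if $T$ is not integrable. We have $m_r=\E_P[v_r|T]$, and $z_r$ is orthogonal to $M_r\beta_r$. Since $|dt|=dr/r^2$,
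\begin{equation}\label{WK}
\int_0^1\E_P|z_r|^2dr=W(T),\qquad\int_0^1r(1-r)|M_r|^2dr=K(T),
\end{equation}
and hence
\[
V:=\int_0^1\E_P\Var_P(v_r|T)\,dr=W(T)+K(T).
\]
For $r'<r<R$, the Markov property shows that $v_r$ and $T$ are conditionally independent given $(B_{r'},B_R)$. Therefore
\begin{equation}\label{markov}
\E_P\Var_P(v_r|B_{r'},B_R)=\E_P\Var_P(v_r|B_{r'},B_R,T)\le\E_P\Var_P(v_r|T).
\end{equation}

The first lemma is a standard estimate from the theory of Hellinger processes (cf.\ \cite[Chapters~IV and V]{JS}). For deterministic $b\in L^2([0,R];\R^d)$, let $Q^b$ be the law of Brownian motion with drift $b$. Let $\D_R$ denote $\D$ for the restrictions of two measures to $\F_R$. If $b$ is constant, the density of $P$ with respect to $Q^b$ on $\F_R$ is a function of $B_R$, and so $\D_R(P,Q^b)=\D(B_R,\CN(Rb,RI))$, with $B_R$ distributed under $P$.

\begin{lemma}\label{energy}
Let $0<R\le1$, and put $e=\int_0^R|v_r-b_r|^2dr$. If $\E$ denotes expectation under either $P$ or $Q^b$, then
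\[
\tfrac14\D_R(P,Q^b)\le\E[e\wedge1]\le12\,\D_R(P,Q^b).
\]
\end{lemma}

\pf The case $R=1$ follows by a limit, so let $R<1$. Under either measure, the density process of the other is $Z^2=\exp(N-\frac12\langle N\rangle)$, where $N$ is a continuous local martingale with $\langle N\rangle_R=e$. Put $a=\E[e\wedge1]$ and $h=\D_R(P,Q^b)=2(1-\E Z_R)$. For every stopping time $\sigma\le R$ we have $\E(Z_\sigma-1)^2=2(1-\E Z_\sigma)\le h$.

Let $\sigma$ be the time when $\langle N\rangle$ reaches $1$, or $R$ if it does not. By Jensen's inequality, $\E Z_\sigma\ge\exp(-a/4)\ge1-a/4$. Since $z\le\frac32+\frac12(z-1)^2$, it follows that $\E[Z_\sigma;e\ge1]\le7a/4$. Thus $\E Z_R\ge\E[Z_\sigma;e<1]\ge1-2a$, which is the first inequality.

Now let $\sigma$ be the time when $Z$ reaches $\frac12$, or $R$ if it does not. The process $Z+\frac18\int Z\,d\langle N\rangle$ is a positive local martingale, so $\frac1{16}\E\langle N\rangle_\sigma\le1-\E Z_\sigma\le h/2$. The event $\{\sigma<R\}$ has probability at most $4\E(Z_\sigma-1)^2\le4h$. Hence $a\le8h+4h$. \qed

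For the proof of Proposition~\ref{key} we may assume that $V<\infty$. Put
\[
a(R)=\inf_{b\in\R^d}\D_R(P,Q^b)=\inf_{b\in\R^d}\D\big(\sqrt R\,T+\sqrt{1-R}\,G,\ \CN(b,I)\big).
\]
The law of $\sqrt R\,T+\sqrt{1-R}\,G$ is continuous in total variation for $R\in[0,1]$. So $a$ is continuous, and $a(0+)=0$. The next two lemmas compare $a(R/4)$ with $a(R)$ in opposite directions.

\begin{lemma}\label{gain}
For $0<R<1$, $\ a(R/4)\le C(V+a(R)^2)$.
\end{lemma}

\pf We may translate $T$, so it suffices to prove the bound with $h=\D_R(P,Q)$ in place of $a(R)$. We may also assume that $V+h$ is smaller than a suitable universal constant.

Regard $v$ and $\bar v=(\E_P[v_r|B_R])_r$ as random elements of $\CH=L^2([0,R/4];\R^d)$. The event $\Gamma=\{\phi_R(B_R)\ge\frac14\}$ satisfies
\begin{equation}\label{good}
Q(\Gamma^c)\le4h,\qquad\E_Q\big[1_\Gamma\|v-\bar v\|^2\big]\le4V,
\end{equation}
the second estimate by \eqref{markov}.

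We centre $v$ in the manner of Huber's estimator. Let $\pi$ be the nearest point projection onto the closed unit ball of $\CH$. It is $1$-Lipschitz. It is also the gradient of the convex function $\Psi$ which equals $\|x\|^2/2$ on the ball and $\|x\|-\frac12$ outside. The function $b\mapsto\E_Q[\Psi(v-b)-\Psi(v)]$ is convex, continuous and coercive on $\CH$, so it has a minimizer $b$, and $\E_Q\pi(v-b)=0$. Put
\[
U=\pi(v-b),\qquad U'=1_\Gamma\,\pi(\bar v-b),\qquad x^2=\E_Q\|U\|^2=\E_Q\big[\|v-b\|^2\wedge1\big].
\]
By \eqref{good}, $1_\Gamma U-U'$ has norm at most $2\sqrt V$ in $L^2(Q;\CH)$. Therefore $U'$ has norm at most $x+2\sqrt V$.

On functions of $B_R$, the map $\E_Q[\,\cdot\,|\F_{R/4}]$ is the Ornstein--Uhlenbeck operator with correlation $\frac12$. It has norm $\frac12$ on centred $L^2$ functions, and by Nelson's hypercontractivity theorem it is a contraction from $L^2$ to $L^4$. Now $U$ is centred and $\F_{R/4}$-measurable, while $U'$ and $\Gamma$ depend only on $B_R$. With $q=Q(\Gamma^c|\F_{R/4})$ we obtain
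\[
\E_Q\langle U,U'\rangle\le\tfrac12x(x+2\sqrt V),\qquad Q(q>\tfrac14)\le4^4Q(\Gamma^c)^2\le Ch^2 .
\]
As $\|U\|\le1$, it follows that
\begin{align*}
x^2&=\E_Q\big[q\|U\|^2\big]+\E_Q\langle U,1_\Gamma U-U'\rangle+\E_Q\langle U,U'\rangle\\
&\le\tfrac14x^2+Ch^2+2x\sqrt V+\tfrac12x(x+2\sqrt V).
\end{align*}
Thus $x^2\le C(V+h^2)$.

It remains to replace $Q$ by $Q^b$. By Lemma~\ref{energy}, $\|b\|^2\wedge1\le2x^2+24h$, so $s:=\|b\|^2\le C(V+h)\le1$. The density $L=dQ^b/dQ$ satisfies
\[
\E_Q[L;L>2]\le2\,\E_Q(L-1)^4=2(e^{6s}-4e^{3s}+6e^s-3)\le Cs^2 .
\]
Hence $\E_{Q^b}[\|v-b\|^2\wedge1]\le2x^2+Cs^2\le C(V+h^2)$. Under $Q^b$, the vector $B_{R/4}$ is Gaussian with covariance $(R/4)I$. So $a(R/4)\le\D_{R/4}(P,Q^b)$, and Lemma~\ref{energy} finishes the proof. \qed

\begin{lemma}\label{growth}
For $0<R\le\frac78$, $\ a(R)\le C(V+a(R/4))$.
\end{lemma}

\pf We work under $P$. Put $\psi(r)=\E[e_r\wedge1]$. By translation and Lemma~\ref{energy}, it suffices to show that $\psi(R)\le C(V+\psi(R/4))$. Introduce the following functions of $T$:
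\[
\bar e_r=\int_0^r|m_s|^2ds,\qquad\omega_r=\Var(v_r|T),\qquad\omega=\int_0^1\omega_r\,dr .
\]
Then $\E\omega=V$. With $\bar\psi(r)=\E[\bar e_r\wedge1]$, the triangle inequality gives
\begin{equation}\label{psi}
\psi\le2\bar\psi+2V,\qquad\bar\psi\le2\psi+2V .
\end{equation}
Let $\sigma$ be the time when $e_r$ reaches $4$, or $R$ if it has not done so by then. For $r\le R$, \eqref{ell} gives
\begin{equation}\label{stopped}
\E\,\ell_{r\wedge\sigma}^2\le2\E(e_r\wedge4)+\tfrac12\E(e_r\wedge4)^2\le16\psi(r).
\end{equation}

Fix $r\in(0,R]$, and condition on a value of $T$ for which $\bar e_r\le1$ and $\omega\le\frac12$. If $e_r\ge4$, then $\int_0^r|v_s-m_s|^2ds\ge1$. So the event $\Gamma=\{e_r<4\}$ has conditional probability at least $\frac12$, and $\ell_r=\ell_{r\wedge\sigma}$ on $\Gamma$.

Given $T$, the vector $\beta_r$ has law $\CN(0,r(1-r)I)$, and $\ell_r-m_r\cdot\beta_r$ is a smooth function of $\beta_r$ with gradient $v_r-m_r$. By the Gaussian Poincar\'e inequality,
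\[
\ell_r=\kappa+m_r\cdot\beta_r+\eta,\qquad\E[\eta^2|T]\le r(1-r)\omega_r,
\]
where $\kappa$ depends only on $T$ and $r$. A real Gaussian variable $\zeta$ with any mean and with variance $s^2>0$ lies in $[-s/4,s/4]$ with probability less than $\frac14$. Hence $\E[\zeta^2;\Gamma]\ge s^2/64$ for every event $\Gamma$ of probability at least $\frac12$. Applying this to $\zeta=\kappa+m_r\cdot\beta_r$, we get
\[
|m_r|^2\le128\Big(\frac{\E[\ell_{r\wedge\sigma}^2|T]}{r(1-r)}+\omega_r\Big)\qquad\text{on }\{\bar e_r\le1,\ \omega\le\tfrac12\}.
\]

The derivative of $\bar e_r\wedge1$ is $|m_r|^21_{\{\bar e_r<1\}}$ almost everywhere, and $P(\omega>\frac12)\le2V$. Together with \eqref{psi} and \eqref{stopped}, this gives
\[
\psi(r)\le C\big(\psi(R/4)+V\big)+C\int_{R/4}^r\frac{\psi(s)}{s(1-s)}\,ds,\qquad R/4\le r\le R .
\]
Since $\int_{R/4}^R\frac{ds}{s(1-s)}\le8\log4$, the claim follows from Gronwall's lemma. \qed

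\pf[Proof of Proposition~\ref{key}.] By Lemmas~\ref{gain} and~\ref{growth}, $a(R)\le C_1(V+a(R)^2)$ for $R\le\frac78$. Suppose that $V<1/(4C_1^2)$. Then $a(R)\le1/(2C_1)$ implies $a(R)\le2C_1V<1/(2C_1)$. As $a$ is continuous and $a(0+)=0$, the bound $a(R)\le2C_1V$ holds on all of $(0,\frac78]$. For larger $V$ we use $a\le2$. In either case,
\begin{equation}\label{onescale}
a(\tfrac78)\le CV .
\end{equation}

This holds for every $\phi$, and we now apply it to conditional laws. For $k\ge0$ put $r_k=1-2^{-k}$ and $L_k=r_{k+3}-r_k$. Given $B_{r_k}=x$, the process $(B_{r_k+uL_k}-x)/\sqrt{L_k}$, $0\le u\le1$, has a law of the same form as $P$, with $\phi$ replaced by $\phi_{r_{k+3}}(x+\sqrt{L_k}\,\cdot\,)/\phi_{r_k}(x)$. Its F\"ollmer drift is $\sqrt{L_k}\,v_{r_k+uL_k}$. If $V_k(x)$ denotes the corresponding value of $V$, then by \eqref{markov},
\[
\sum_{k\ge0}\E_PV_k(B_{r_k})\le\sum_{k\ge0}\int_{r_k}^{r_{k+3}}\E_P\Var_P(v_r|T)\,dr\le3V .
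\]
The interval $\Lambda_k=[r_k,r_{k+2}]$ corresponds to $0\le u\le\frac67$, and $\frac67<\frac78$. Let $b_0\in\R^d$ be deterministic. For $k\ge1$, let $b_k$ be the (random) average of $v$ over $\Lambda_k$. Put $O_k=\int_{\Lambda_k}|v_r-b_k|^2dr$. The average minimizes this integral among constants, so \eqref{onescale} and Lemma~\ref{energy} give
\begin{equation}\label{osc}
\inf_{b_0}\sum_{k\ge0}\E_P[O_k\wedge1]\le CV .
\end{equation}

The intervals $\Lambda_i$ and $\Lambda_{i+1}$ overlap in length $2^{-i-2}$. Hence $|b_{i+1}-b_i|\le2^{1+i/2}(O_i^{1/2}+O_{i+1}^{1/2})$, and
\[
2^{-k/2}|b_k-b_0|\le2\sum_{i<k}2^{-(k-i)/2}\big(O_i^{1/2}+O_{i+1}^{1/2}\big).
\]
Convolution with a summable sequence is bounded on $\ell^2$. Therefore, path by path,
\[
\int_0^1|v_r-b_0|^2dr\le2\sum_k\big(O_k+2^{-k}|b_k-b_0|^2\big)\le C\sum_kO_k .
\]
Take the minimum with $1$, and apply \eqref{osc} and Lemma~\ref{energy} with $R=1$. \qed

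We turn to the choice of the covariance. The infimum defining $\D(T)$ is attained. Indeed, the Hellinger affinity $1-\frac12\D(T,\CN(b,\Sigma))$ is positive and continuous in $(b,\Sigma)$. It tends to zero when $(b,\Sigma)$ leaves all compact subsets of the parameter space, because the square roots of the Gaussian densities then tend weakly to zero in $L^2$.

\begin{lemma}\label{cov}
There is $c_0>0$ with the following property. If $\D(T)=\D(T,\CN(0,I))$ and $\D(T)+W(T)\le c_0$, then
\[
K(T)\le C\big(W(T)+\D(T)^{3/2}\big).
\]
\end{lemma}

\pf Write $h=\D(T)$, $W=W(T)$ and $\phi=\phi(B_1)$. Expectations and the norms $\|\cdot\|_p$ now refer to $Q$. Fix a compact interval $\Lambda\subset(0,1)$, and regard processes as random elements of $L^2(\Lambda;\R^d)$, with norm $\|\cdot\|$. The process $y_r=M_r\beta_r$ is centred, Gaussian and independent of $B_1$. Put $k=\|y\|_2<\infty$, so that $\|y\|_4\le3^{1/4}k$. By \eqref{WK}, it suffices to prove $k\le C(\sqrt W+h^{3/4})$ and to let $\Lambda$ increase to $(0,1)$.

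Let $u_r=v_r1_{\{e_r<1\}}$ and $N=\int_0^1u\cdot dB$. By Lemma~\ref{energy},
\begin{equation}\label{N}
Q(e_1\ge1)\le\E[e_1\wedge1]=\E N^2\le12h .
\end{equation}
We estimate $\E\langle u,y\rangle$ in two ways.

The variable $\Delta=N-2(\sqrt\phi-1)$ satisfies $\|\Delta\|_2\le C\sqrt h$. Hence $\E[|\Delta|;e_1\ge1]\le Ch$. On $\{e_1<1\}$ we have $\log\phi=N-e_1/2$. Since $0\le s-1-\log s\le(s-1)\log s$ for $s>0$, on that event
\[
|\Delta|\le e_1/2+|\sqrt\phi-1|\,|N-e_1/2| .
\]
By \eqref{N} and the Cauchy--Schwarz inequality, $\|\Delta\|_1\le Ch$. Interpolation gives $\|\Delta\|_{4/3}\le Ch^{3/4}$.

The variable $Z=\int_\Lambda(1-r)M_rB_r\cdot dB_r$ belongs to the second Wiener chaos, so $\|Z\|_4\le3\|Z\|_2\le3k$ by hypercontractivity. Differentiating the Hellinger affinity in $\Sigma$ at its maximum shows that $\sqrt\phi$ is orthogonal to $\He_\nu(B_1)$ for $|\nu|=2$. As $\E[Z|B_1]$ is a combination of these polynomials, $\E[(\sqrt\phi-1)Z]=0$. Moreover, $\E[\beta_r|\F_r]=(1-r)B_r$. The It\^o isometry thus yields
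\begin{equation}\label{first}
\E\langle u,y\rangle=\E[NZ]=\E[\Delta Z]\le Ch^{3/4}k .
\end{equation}

For the second estimate, note that $Q\le4P$ on $\{\phi\ge\frac14\}$. So \eqref{decomp} holds $Q$-a.s.\ on this event, and $\E[\|z\|^2;\phi\ge\frac14]\le4W$. Given $B_1$, the symmetry of $y$ implies that $\|m+y\|\ge\|m\|$ with probability at least $\frac12$. Therefore
\[
\E\big[\|m\|^2\wedge1;\ \phi\ge\tfrac14\big]\le2\,\E\big[\|v-z\|^2\wedge1;\ \phi\ge\tfrac14\big]\le C(h+W).
\]
Put $\Gamma=\{\phi\ge\frac14,\ \|m\|\le1\}$ and $\Gamma'=\Gamma\cap\{e_1<1\}$. Since $Q(\phi<\frac14)\le4h$, both $Q(\Gamma'^c)$ and $\|1_\Gamma m\|_2^2$ are at most $C(h+W)$. On $\Gamma'$ we have $u=m+y+z$, so
\[
u=1_\Gamma m+y+1_{\Gamma'}z+1_{\Gamma'^c}(u-1_\Gamma m-y).
\]
The first term is a function of $B_1$, and hence is orthogonal to $y$. Taking the inner product with $y$ and using \eqref{first} and H\"older's inequality, we find
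\[
k^2\le Ch^{3/4}k+2\sqrt W\,k+C(h+W)^{1/4}\big(\sqrt{h+W}+k\big)k .
\]
If $c_0$ is small, the term in $k^2$ on the right can be absorbed, and $k\le C(\sqrt W+h^{3/4})$. \qed

\begin{cor}\label{flow}
Let $T$ have a density. Suppose that $W(AT^{(s)})\le\eps$ for all $s\ge0$ and all invertible matrices $A$. Then $\D(T)\le C\eps$.
\end{cor}

\pf The quantity $\D(T)$ is invariant under invertible affine maps. The law of $T^{(s)}/\sqrt{1+s}$ is continuous in total variation for $s\in[0,\infty]$. So $h(s)=\D(T^{(s)})$ is continuous and tends to $0$ at infinity. For each $s$, apply an affine map which carries a Gaussian law nearest to $T^{(s)}$ to $\CN(0,I)$. Proposition~\ref{key} and Lemma~\ref{cov} give
\[
h(s)\le C_2\big(\eps+h(s)^{3/2}\big)\qquad\text{whenever }h(s)+\eps\le c_0 .
\]
Fix $h_*\in(0,c_0/2]$ with $C_2\sqrt{h_*}\le\frac12$. Since $\D\le2$, we may assume that $\eps<\min\{c_0/2,\,h_*/(2C_2)\}$. Then $h(s)\le h_*$ implies $h(s)\le2C_2\eps<h_*$. By continuity this bound propagates from large $s$ down to $s=0$. \qed

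Next we relate $W$ to Fisher information. We use Stam's projection identity \cite{St}: the score of a sum of independent vectors is the conditional expectation, given the sum, of the score of either summand. The first step in the proof of (ii) is the variance drop argument of \cite{ABBN,Sh,MB}.

\begin{lemma}\label{fisher}
Let $t>0$.
\begin{enumerate}
\item[(i)] In the setting of Theorem~\ref{stam}, put $\mu=1-\lambda$ and $Z=\sqrt\lambda X+\sqrt\mu Y$. Then
\[
\lambda F(X^{(t)})+\mu F(Y^{(t)})-F(Z^{(t)})\ge\lambda\mu\big(w_t(X)+w_t(Y)+t|J_t(X)-J_t(Y)|^2\big).
\]
\item[(ii)] In the setting of Theorem~\ref{classical}, $\ F(S_n^{(t)})-F(S_{n+1}^{(t)})\ge w_t(S_n)/(2n)$.
\end{enumerate}
\end{lemma}

\pf (i) Use independent noises $G_1,G_2$ for $X,Y$, and the noise $G=\sqrt\lambda G_1+\sqrt\mu G_2$ for $Z$. Let $g_\nu=g_\nu(X)$ and $g'_\nu=g'_\nu(Y)$ be the Hermite coefficients of the two scores. Recall that $\E[\He_\nu(G_1)|G]=\lambda^{|\nu|/2}\He_\nu(G)$. As $Z^{(t)}$ is a function of $(X,Y,G)$, the projection identity gives
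\begin{align*}
F(Z^{(t)})&\le\E\big|\E[\sqrt\lambda\,j_t(X)+\sqrt\mu\,j_t(Y)\,|\,X,Y,G]\big|^2\\
&=\sum_\nu\E\big|\lambda^{(|\nu|+1)/2}g_\nu+\mu^{(|\nu|+1)/2}g'_\nu\big|^2 .
\end{align*}
Subtract the term of index $\nu$ from $\lambda\E|g_\nu|^2+\mu\E|g'_\nu|^2$. For $\nu=0$ the difference is zero, because $g_0$ and $g_0'$ are independent and centred. For $|\nu|=1$ it equals
\[
\lambda\mu\,\E|g_\nu-g'_\nu|^2=\lambda\mu\big(\Var g_\nu+\Var g'_\nu+|\E g_\nu-\E g'_\nu|^2\big).
\]
For $|\nu|\ge2$, convexity bounds the subtracted term by $\lambda^{|\nu|}\E|g_\nu|^2+\mu^{|\nu|}\E|g'_\nu|^2$. The difference is then at least $\lambda\mu(\E|g_\nu|^2+\E|g'_\nu|^2)$. Summing over $\nu$ proves (i).

(ii) The case $n=1$ follows from (i), so let $n\ge2$. Give each $X_i$ its own noise $G_i$. Let $j=j_t(S_n)=\sum_{k=1}^nj_{[k]}$ be the Hoeffding decomposition with respect to the independent pairs $(X_i,G_i)$. Thus $j_{[k]}$ is the sum of the orthogonal components which involve exactly $k$ pairs. Let $j^{(i)}$ be the copy of $j$ formed from the $n+1$ pairs with the $i$th omitted. By the projection identity, $j_t(S_{n+1})$ is a conditional expectation of $(n(n+1))^{-1/2}\sum_ij^{(i)}$. A component involving $k$ given pairs occurs in $n+1-k$ of the $j^{(i)}$, and $\binom{n+1}k(n+1-k)=(n+1)\binom nk$. Hence
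\[
F(S_{n+1}^{(t)})\le\sum_{k=1}^n\frac{n+1-k}n\,\E|j_{[k]}|^2\le F(S_n^{(t)})-\frac1n\big(\E|j|^2-\E|j_{[1]}|^2\big).
\]
In terms of the Hermite coefficients $g_\nu=g_\nu(S_n)$,
\[
\E|j_{[1]}|^2=n\,\E\big|\E[j|X_1,G_1]\big|^2=\sum_\nu n^{1-|\nu|}\,\E\big|\E[g_\nu|X_1]\big|^2 .
\]
By symmetry and Bessel's inequality, $\Var\E[g_\nu|X_1]\le\frac1n\Var g_\nu$. So the term of index $\nu$ is at most $\E|g_0|^2$ if $\nu=0$, at most $|\E g_\nu|^2+\frac1n\Var g_\nu$ if $|\nu|=1$, and at most $\frac1n\E|g_\nu|^2$ otherwise. Thus $\E|j|^2-\E|j_{[1]}|^2\ge(1-\frac1n)w_t(S_n)\ge\frac12w_t(S_n)$. \qed

Finally we need \eqref{bruijn} without moments. De Bruijn's identity was extended to that setting in \cite{GK,EGK}. We include a truncation argument in the same spirit, which also covers $t\to\infty$.

Let $H_0$ denote discrete entropy, and let $[T]$ be the coordinatewise integer part of $T$. Then $H(T)\le H_0([T])$. Finiteness of $H_0([\,\cdot\,])$ is preserved by sums and affine maps, since the new integer part is determined by the old ones up to boundedly many choices.

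\begin{lemma}\label{tech}
\begin{enumerate}
\item[(i)] If $U,U'$ are independent, and $U$ and $U+U'$ have finite entropy, then $H_0([U'])<\infty$.
\item[(ii)] If $T$ has finite entropy and $H_0([T])<\infty$, then \eqref{bruijn} holds for $T$, as an improper integral.
\end{enumerate}
\end{lemma}

\pf (i) The mutual information of $U'$ and $U+U'$ is $H(U+U')-H(U)<\infty$. Conditioning on the indicator of an event increases mutual information by at most $\log2$. So it remains finite conditionally on an event $\{|U|\le R\}$ of positive probability. On that event the law of $U'$ is unchanged, and $U+U'$ determines $[U']$ up to boundedly many choices. Hence $H_0([U'])<\infty$.

(ii) Put $\bar H_t(T)=H(T^{(t)}/\sqrt{1+t})$. For bounded $T$, this function tends to $H(T)$ at $0$ and to $\frac d2\log(2\pi e)$ at $\infty$, and its increments are the integrals of $\frac12(F(T^{(t)})-\frac d{1+t})$. We extend these three properties to unbounded $T$.

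Let $T_k$ and $T_k'$ be $T$ conditioned to lie inside and outside $[-k,k)^d$, and let $p_k$ be the probability of the latter event. Then
\[
0\le\bar H_t(T)-(1-p_k)\bar H_t(T_k)-p_k\bar H_t(T_k')\le-p_k\log p_k-(1-p_k)\log(1-p_k).
\]
Moreover, for all $t\ge0$,
\[
\min\{H(T_k'),0\}-\tfrac d2\log2\le\bar H_t(T_k')\le H_0([T_k'])+\tfrac d2\log(2\pi e).
\]
For the lower bound compare with either summand of $T_k'+\sqrt t\,G$, and for the upper bound condition on $[T_k']$. The hypotheses imply that $p_kH(T_k')\to0$ and $p_kH_0([T_k'])\to0$. So $(1-p_k)\bar H_t(T_k)\to\bar H_t(T)$ uniformly in $t\ge0$, which gives the two limits.

Let $f$ and $\varphi_t$ be the densities of $T$ and $\sqrt t\,G$, and put $f_{k,t}=(f1_{[-k,k)^d})*\varphi_t$. Then $(1-p_k)F(T_k^{(t)})=\int|\nabla f_{k,t}|^2/f_{k,t}$. The integrand converges pointwise to $|\nabla f_t|^2/f_t$. By Cauchy--Schwarz it is dominated by $f*(|\nabla\varphi_t|^2/\varphi_t)$, whose integral is $d/t$. The formula for the increments therefore passes to the limit on compact subintervals of $(0,\infty)$. \qed

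\pf[Proof of Theorem~\ref{classical}.] We may assume that $\delta=H(S_{n+1})-H(S_n)$ is finite. By Lemma~\ref{tech}(i), $H_0([X_1])<\infty$. Hence \eqref{bruijn} applies to $S_n$, to $S_{n+1}$, and to all invertible linear images of their Gaussian perturbations. By Lemma~\ref{fisher}(ii),
\[
\delta=\frac12\int_0^\infty\big[F(S_n^{(t)})-F(S_{n+1}^{(t)})\big]dt\ \ge\ \frac{W(S_n)}{4n},
\]
and the integrand is nonnegative. Replacing each $X_i$ by $X_i^{(s)}$ restricts the integral to $(s,\infty)$, so it does not increase $\delta$. An invertible linear map leaves $\delta$ unchanged. Thus $W(AS_n^{(s)})\le4n\delta$ for all $s\ge0$ and all invertible $A$, and Corollary~\ref{flow} gives \eqref{main}.

If $\delta=0$, then $S_n$ is Gaussian, because the infimum $\D(S_n)$ is attained. Taking the continuous $n$th root of its characteristic function shows that $X_1$ is Gaussian. \qed

\pf[Proof of Theorem~\ref{stam}.] Let $\delta$ be the deficit, which we may assume finite, and put $\eps=2\delta/(\lambda(1-\lambda))$. By Lemma~\ref{tech} and Lemma~\ref{fisher}(i),
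\begin{equation}\label{last}
W(X)+W(Y)+\int_0^\infty t\,|J_t(X)-J_t(Y)|^2dt\le\eps .
\end{equation}
As in the preceding proof, the same bound holds for $AX^{(s)}$ and $AY^{(s)}$. So $\D(X)\le C\eps$ by Corollary~\ref{flow}.

After applying one invertible affine map to both vectors, we may assume that $\CN(0,I)$ is a Gaussian law nearest to $X$. We may also assume that $\eps$ is small, since $\D\le2$. Then Lemma~\ref{cov} gives $K(X)\le C\eps$, and \eqref{last} gives $K(Y)\le2K(X)+2\eps\le C\eps$. By Proposition~\ref{key}, $\inf_{b'}\D(Y,\CN(b',I))\le C\eps$. \qed

\begin{rem}
Neither the factor $1/n$ nor the power of $\D$ in \eqref{main} can be improved. Let $X_1$ be a standardized gamma variable with shape parameter $\theta$, so that $S_n$ is standardized gamma with shape $n\theta$. As a function of the shape $s$, the entropy of the standardized law has derivative
\[
1+(1-s)(\log\Gamma)''(s)-\frac1{2s}=\frac1{3s^2}+O(s^{-3}).
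\]
Hence $H(S_{n+1})-H(S_n)\le C/(n^2\theta)$ when $n\theta$ is large. In that range $S_n$ is close to $\CN(0,1)$ in total variation, so a nearest Gaussian has bounded parameters. By Cauchy--Schwarz, its first three moments differ from those of $S_n$ by at most $C\D(S_n)^{1/2}$. The third cumulant of $S_n$ is $2/\sqrt{n\theta}$, and so $\D(S_n)\ge c/(n\theta)$. Both sides of \eqref{main} are therefore of order $1/(n^2\theta)$.

The pair $X\sim\CN(0,2)$, $Y\sim\CN(0,1)$ has deficit $\frac12\log(1+\lambda)-\frac\lambda2\log2$. This shows that the factor $\lambda(1-\lambda)$ in Theorem~\ref{stam} also has the optimal order.
\end{rem}

\end{document}
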